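\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb}

\newcommand\res{\mathord{\upharpoonright}}
\newcommand\cat{^{\mathord{\frown}}}
\newcommand\iv{^{-1}}
\newcommand\lh{\mathrm{lh}}
\newcommand\DD{{\mathcal D}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}

\newenvironment{itemizz}{\begin{itemize}\setlength{\itemsep}{-1mm}}{\end{itemize}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{{\bf Proof.}}{\hfill$\square$\medskip}
\newenvironment{proofof}[1]{\medskip\textbf{Proof of #1.}}{\hfill$\square$\medskip}

\begin{document}

\title{Perfectly Normal Continua and Inductive Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In ZFC, there is a hereditarily separable perfectly normal continuum $X$
with $\dim X = 1$ and $\ind X = \infty$. Every continuous map from $X$
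into a metric space is constant on some homeomorphic copy of $X$.
\end{abstract}

\section{Introduction}
\label{sec-intro}
Our spaces are Hausdorff, and a \emph{continuum} is a connected compactum.
HS and HL abbreviate hereditarily separable and hereditarily Lindel\"of.
For compacta, HL is the same as perfectly normal.

Hart and Kunen \cite{HK2, HK3} studied how much of the pathology of
continua survives when the continuum is required to be small.
From $\diamondsuit$ they built an infinite HS and HL continuum which is
\emph{weird}, meaning that none of its perfect subsets is totally
disconnected, and from CH they built a first countable one.
They also showed that PFA refutes the HL example.
We consider two other kinds of pathology, and show that these occur among
HL continua with no extra axioms at all.

The first is a gap between the covering dimension, $\dim$, and the
inductive dimension, $\ind$. The two agree for metric compacta.
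Compacta with $\dim X < \ind X$ were found by Lunc and Lokucievski\u{\i}
in 1949 (see \cite{ENG}). Fedorchuk \cite{FED} gave a separable first
countable example, and Filippov \cite{FIL} obtained perfectly normal ones
from CH. The second is the failure of the following property (see
Tkachuk \cite{TK}):

\begin{definition}
A compactum is \emph{metrizably fibered} iff it has a continuous map
into a metric space all of whose fibers are metrizable.
\end{definition}

A compact Suslin line is HL and is not metrizably fibered.
Gruenhage and Moore \cite{GM} ask whether PFA makes every HL compactum
metrizably fibered. This is a weak form of Fremlin's problem, which asks
for fibers of size at most two.
We know of no earlier ZFC example of an HL compactum which has
$\dim X < \ind X$, or which is not metrizably fibered.
One space does both:

\begin{theorem}
\label{thm-main}
There is an HS and HL continuum $X$ of weight $\aleph_1$ such that:
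\begin{itemizz}
\item[1.] $\dim X = 1$.
\item[2.] For some $o \in X$, the boundary of every sufficiently small
open neighborhood of $o$ contains a copy of $X$.
\item[3.] Every continuous map from $X$ into a metric space is constant
on a copy of $X$.
\end{itemizz}
\end{theorem}

By (2), $\ind X = \infty$, and even the transfinite extension of $\ind$
is undefined for $X$. By (3), $X$ is not metrizably fibered.
The same construction yields:

\begin{theorem}
\label{thm-finite}
For each positive integer $n$, there is an HS and HL continuum with
$\dim = 1$ and $\ind = \Ind = n$.
\end{theorem}

\begin{theorem}
\label{thm-embed}
Let $Y_\alpha$, for $\alpha < \omega_1$, be nonempty HS and HL compacta.
Then some HS and HL continuum contains pairwise disjoint copies of all the
$Y_\alpha$, placed so that each continuous map into a metric space is
constant on all but countably many of them.
\end{theorem}

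We use Fedorchuk's method of resolutions \cite{FED}, which blows up points
of a given space into continua. The given space cannot be metric.
Kunen \cite{KU} showed that $\mathrm{MA} + \neg\mathrm{CH}$ is consistent
with an HL resolution of uncountably many points of the square into circles,
but that PFA refutes such spaces; Koszmider \cite{KO} treats more general
resolutions of metric compacta under OCA. So, we resolve the following
space instead:

\begin{theorem}
\label{thm-host}
There is a zero-dimensional HS and HL compactum $H$ of weight $\aleph_1$,
with pairwise disjoint Cantor subsets $C_\alpha$ for $\alpha < \omega_1$,
such that each continuous real-valued function on $H$ is constant on all
but countably many $C_\alpha$.
\end{theorem}

Most of the work is in proving this.
As in \cite{HK2}, we build an inverse limit in $\omega_1$ steps, and
arrange that a closed set which contains one full fiber contains everything
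above that fiber. In \cite{HK2}, the first full fiber is supplied by
$\diamondsuit$. Here it comes from a symmetry between the branches of a
coherent Aronszajn tree, described in Section \ref{sec-tree}.
Section \ref{sec-rel} gives the successor steps, and
Section \ref{sec-host} proves Theorem \ref{thm-host}.
Theorem \ref{thm-main} is proved in Section \ref{sec-cont}, and
Theorems \ref{thm-finite} and \ref{thm-embed} in Section \ref{sec-rem}.
These last two sections use only the statement of Theorem \ref{thm-host}.

\section{Trees and Orders}
\label{sec-tree}

Fix 1-1 functions $e_\beta : \beta \to \omega$, for $\beta < \omega_1$,
such that $e_\alpha$ and $e_\beta \res \alpha$ differ in only finitely many
places whenever $\alpha < \beta$; see \cite{KUB}, \S II.5. Let
\[
T = \{e_\beta \res \alpha : \alpha \le \beta < \omega_1\} \ \ .
\]
Write $\lh(t)$ for the domain of $t$, and $T_\alpha$ for the countable set
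of nodes of length $\alpha$. Let $T^+$ be the set of nodes of successor
length.

\begin{definition}
If $t \in T_{\alpha+1}$, then its \emph{level} is $\alpha$, its
\emph{label} is $t(\alpha)$, and
\begin{align*}
L(t) &= \{\xi < \alpha : t(\xi) < t(\alpha)\} \ \ , \\
p(t) &= \max\big(\{0\} \cup L(t) \cup
\{\xi < \alpha : t(\xi) \ne e_\alpha(\xi)\}\big) \ \ .
\end{align*}
The \emph{type} of $t$ is $(\alpha, t(\alpha), L(t), p(t))$.
\end{definition}

Both sets displayed are finite. We often use the following fact: if
$a \subseteq \lh(t)$ is finite, then $a \subseteq L(t \res (\xi+1))$ for
all but finitely many $\xi < \lh(t)$ above $a$.

A \emph{model} is a countable elementary submodel $M$ of a suitably large
$H(\theta)$ which contains all the objects fixed in our construction.
Let $\delta_M = M \cap \omega_1$.

\begin{lemma}
\label{lemma-tree}
\begin{itemizz}
\item[1.] Suppose that $A \subseteq T$ has nodes of arbitrarily large
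countable length, and $M$ is a model with $A \in M$. Then
$\{t(\delta_M) : t \in A \ \&\ \lh(t) > \delta_M\}$ is infinite.
\item[2.] If $\delta$ is a limit and $t_1, t_2 \in T_\delta$, then
$t_1 \res (\xi+1)$ and $t_2 \res (\xi+1)$ have the same type for all
sufficiently large $\xi < \delta$.
\end{itemizz}
\end{lemma}
\begin{proof}
For (1), let $E$ be the set of $\xi$ such that
$\{t(\xi) : t \in A \ \&\ \lh(t) > \xi\}$ is finite.
If $E$ were uncountable, then infinitely many of these finite sets would
have a common bound, and a long enough $t \in A$ would not be 1-1.
So $E$ is countable, and $E \in M$ gives $\delta_M \notin E$.

For (2), let $\Delta$ be the finite set on which $t_1, t_2$ differ, and fix
$\zeta < \delta$ above $\Delta$. For all but finitely many
$\xi \in (\zeta, \delta)$, the number $t_1(\xi) = t_2(\xi)$ exceeds all
values of $t_1$ and $t_2$ on $\Delta \cup \{\zeta\}$. For these $\xi$, the
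two sets $L$ are equal and contain $\zeta$. Then the two values of $p$ are
computed from $[\zeta, \xi]$, where $t_1$ and $t_2$ agree.
\end{proof}

Let $K \subseteq 2^{\omega \times \omega}$ be the compact space of linear
orders on $\omega$. For $y \in K$, let $y^n$ list $\{0, \ldots, n\}$ in the
order $y$. For $t \in T$, let $t^n$ be the finite sequence obtained by
deleting from $t$ all entries greater than $n$.
Let $D = \{0\} \cup \{2^{-n} : n \in \omega\}$.

\begin{definition}
$y$ \emph{fits} $t$ \emph{at} $n$ iff $t^n$ is an initial segment of $y^n$.
If $y$ fits $t$ at every $n$, then $y$ \emph{lies on} $t$ and $d_t(y) = 0$.
Otherwise, $d_t(y) = 2^{-n}$, where $n$ is least such that $y$ does not fit
$t$ at $n$.
\end{definition}

Fitting is preserved if we decrease $n$ or shorten $t$, and
$d_t : K \to D$ is continuous. Also, $y$ lies on $t$ iff $t$ is the
increasing enumeration of an initial segment of $y$. So, every node has some
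$y$ lying on it, and the nodes on which a given $y$ lies form a chain. Call
the union of this chain $u_y$. It is a 1-1 function into $\omega$, so its
length is countable.

The next lemma is the reason for coding by linear orders. Note that its
hypotheses allow $y_1$ and $y_2$ to have unrelated tails.

\begin{lemma}
\label{lemma-sym}
For $i = 1,2$, let $t_i \in T_{\beta+1}$ and $t'_i \in T_{\beta'+1}$, with
$t_i(\beta) = t'_i(\beta') = m_i$. Let $\gamma \le \beta, \beta'$, and assume:
\begin{itemizz}
\item[1.] $t'_i \res \gamma = t_i \res \gamma$.
\item[2.] $t_1, t_2$ agree on $[\gamma, \beta)$, and
$t'_1, t'_2$ agree on $[\gamma, \beta')$.
\item[3.] $y_i$ lies on $t'_i$, and fits $t_i$ at $\max(m_1, m_2)$.
\end{itemizz}
Then $d_{t_1 \res (\xi+1)}(y_1) = d_{t_2 \res (\xi+1)}(y_2)$ for all
$\xi \le \beta$.
\end{lemma}
\begin{proof}
We check that whether $y_i$ fits $t_i \res (\xi+1)$ at $n$ is independent of
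$i$. It does fit if $\xi < \gamma$ or $n \le \max(m_1, m_2)$, so assume
otherwise. Delete all entries greater than $n$ from
$t_i \res ([\gamma, \xi] \cap \beta)$ and from $t'_i \res [\gamma, \beta')$,
and call the results $\sigma$ and $\sigma'$. Neither depends on $i$, and
$m_i$ occurs in neither. The list $y_i^n$ begins with
$(t_i \res \gamma)^n$, followed by $\sigma'$, followed by $m_i$.
So, for $\xi < \beta$ we have a fit iff $\sigma$ is an initial segment of
$\sigma'$, and for $\xi = \beta$ we have a fit iff $\sigma = \sigma'$.
\end{proof}

\section{Some Closed Relations}
\label{sec-rel}

Let $R$ be the Cantor group $2^\omega$, and let $R_k$ be the clopen subgroup
of sequences which vanish below $k$. In $R$, write $0$ and $1$ for the two
constant sequences. Fix a third point $r \in R$ and a countable dense
$Q \subseteq R$. Also fix $w : \omega_1 \to \omega \times Q$ which takes
each value on a stationary set.

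For finite $a \subseteq \alpha$, let $\chi_a \in R^\alpha$ be $1$ on $a$ and
$0$ elsewhere; the length $\alpha$ will be clear from context.
Let $\Omega_\alpha = D \times R^\alpha$. The points $(0, \chi_a)$ of
$\Omega_\alpha$ are \emph{special}, and all other points are \emph{ordinary}.
If $\sigma \in R^\alpha$ and $p < \alpha$, then $\sigma^{>p} \in R^\alpha$
is $0$ on $[0,p]$ and agrees with $\sigma$ elsewhere.
For each $\alpha < \omega_1$, fix a 1-1 map
$k = k_\alpha : [\alpha]^{<\omega} \to \omega$.

For each limit $\alpha$, we need a little more notation.
Let $c_0$ be the point at which $e_\alpha$ is least, and let $c_{n+1}$ be the
point of $(c_n, \alpha)$ at which $e_\alpha$ is least. These
\emph{ladder points} are cofinal in $\alpha$, because the numbers
$e_\alpha(c_n)$ increase. The \emph{blocks} of $\alpha$ are $[0, c_0]$ and
the intervals $(c_n, c_{n+1}]$. Let
\[
\DD_\alpha = \{\chi_b : e_\alpha \mbox{ is decreasing on } b\}
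\subseteq R^\alpha \ \ .
\]
Every set on which $e_\alpha$ decreases is finite, so $\DD_\alpha$ is
countable and closed. To the nonempty $b$ with $\chi_b \in \DD_\alpha$,
assign distinct ladder points $c(b) > \max b$.

Each $t \in T^+$, of level $\alpha$, will get a closed relation
$\Gamma_t \subseteq \Omega_\alpha \times R$. Its section at
$x \in \Omega_\alpha$ is $\Gamma_t(x)$. In the following requirements, $t$
has type $(\alpha, m, L, p)$.

\begin{itemizz}
\item[R1.] $\Gamma_t$ depends only on the type of $t$. If $x$ is ordinary,
then $\Gamma_t(x)$ is a singleton, $\{\Phi_t(x)\}$.
\item[R2.] Each $\Gamma_t(0, \chi_a)$ is nonempty and open, and it is all of
$R$ if $a \subseteq L$.
\end{itemizz}

The next two requirements let a full fiber spread upward. They apply to every
$g \in \Gamma_t(0, \chi_a)$.

\begin{itemizz}
\item[R3.] If $\alpha = \zeta + 1$, then there are
$r_j \in R \setminus \{0,1\}$ converging to $\chi_a(\zeta)$ such that
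$\Phi_t(0, (\chi_a \res \zeta) \cat r_j) \to g$.
\item[R4.] If $\alpha$ is a limit, then there are $\zeta_j \nearrow \alpha$
such that $\Phi_t(0, \sigma_j) \to g$ whenever each $\sigma_j \in R^\alpha$
extends $(\chi_a \res \zeta_j) \cat r$.
\end{itemizz}

The next three let us follow a point exactly through many levels. They apply
when $(0, \sigma)$ is ordinary.

\begin{itemizz}
\item[R5.] If $\alpha = \zeta + 1$ and $\sigma(\zeta) \in \{0,1\}$, then
$\Phi_t(0, \sigma) = 0$.
\item[R6.] If $\alpha$ is a limit and $\sigma^{>p} \in \DD_\alpha$, then
$\Phi_t(0, \sigma) = 0$.
\item[R7.] Suppose that $\alpha$ is a limit, $\sigma \res (p+1) = \chi_a$
with $a \subseteq L$, $\sigma^{>p}$ vanishes outside one block, and
$\sigma(c_n) \in \{0,1\}$ for all $n$. Then $\Phi_t(0, \sigma) = 1$.
\end{itemizz}

The last two, for limit $\alpha$, will produce the first full fiber.

\begin{itemizz}
\item[R8.] Suppose that $a \subseteq L$, and that $b, b'$ are nonempty finite
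subsets of $(p, \alpha)$ with $\chi_b \in \DD_\alpha$,
$\chi_{b \cup b'} \notin \DD_\alpha$, and $\min b' > c(b)$.
If $w(\min b) = (m, v)$, then
$\Gamma_t(0, \chi_{a \cup b \cup b'}) = v + R_{k(a \cup b \cup b')}$.
\item[R9.] Suppose that $t^0, t^1, t^2$ have level $\alpha$ and distinct
labels, and $(d, \sigma)$ is ordinary. Suppose also that $\rho < \alpha$ and
$\sigma \res \rho = \chi_a$, where $a \subseteq L(t^\ell)$ and
$p(t^\ell) < \rho$ for each $\ell$. Then $\Phi_{t^\ell}(d, \sigma) = 1$ for
some $\ell$.
\end{itemizz}

\begin{lemma}
There are closed relations $\Gamma_t$ satisfying {\rm (R1 -- R9)}.
\end{lemma}
\begin{proof}
At level $0$, let the section be $R$ at the special point and $\{0\}$
elsewhere. Now fix $\alpha > 0$ and a metric on $\Omega_\alpha$.
We first make some choices which depend only on $\alpha$.

List $[\alpha]^{<\omega} \times \omega \times Q$ as
$\langle (a_n, m_n, v_n) : n \in \omega \rangle$, with each triple repeated
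infinitely often, and with $a_n \subseteq c_n$ if $\alpha$ is a limit.
We choose pairwise disjoint clopen sets $U_n \subseteq \Omega_\alpha$,
consisting of ordinary points, such that
\[
\sup\{\mathrm{dist}(x, (0, \chi_{a_n})) : x \in U_n\} \to 0 \ \ . \tag{$*$}
\]
If $\alpha = \zeta + 1$, take pairwise disjoint nonempty clopen sets
$W_n \subseteq (\chi_{a_n}(\zeta) + R_n) \setminus \{0,1\}$ and points
$r_n \in W_n$. Let $U_n$ be a clopen neighborhood of
$(0, (\chi_{a_n} \res \zeta) \cat r_n)$, of diameter at most $2^{-n}$,
on which $\sigma(\zeta) \in W_n$.
If $\alpha$ is a limit, take a clopen $W \subseteq R \setminus \{0,1\}$
containing $r$. Let $U_n$ be a clopen neighborhood of
\[
\{(0, \sigma) : \sigma \mbox{ extends } (\chi_{a_n} \res c_n) \cat r\} \ \ ,
\]
lying within $2^{-n}$ of this set, on which $\sigma(c_n) \in W$ and
$\sigma(c_i) \notin W$ for all $i < n$.

If $\alpha$ is a limit, we also choose a locally constant function $\Psi$ from
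$\Omega_\alpha \setminus (\{0\} \times \DD_\alpha)$ into
$(\omega \times Q) \cup \{\star\}$ such that, on this domain:
\begin{itemizz}
\item[a.] $\Psi(0, \sigma) = \star$ if $\sigma$ vanishes outside one block.
\item[b.] $\Psi(0, \sigma) = w(\min b)$ if $b \ne \emptyset$,
$\chi_b \in \DD_\alpha$, and $\sigma$ agrees with $\chi_b$ on $[0, c(b)]$.
\end{itemizz}
This prescribes a constant on one relatively closed set for each block, and
on one for each $b$. These sets form a locally finite family in the domain,
since they can accumulate only to $\{0\} \times \DD_\alpha$.
A $\sigma$ satisfying both (a) and (b) would equal $\chi_b$, which is
excluded. If $\sigma$ satisfies (b) for two sets, then they have the same
minimum. So, we have a locally constant function on a closed subset of a
zero-dimensional separable metric space, and it extends to the whole space.

Now fix a type $(\alpha, m, L, p)$. If $\alpha$ is a successor, let $S$ be the
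family of subsets of $L$. If $\alpha$ is a limit, let
\[
S = \{a \cup b : a \subseteq L \ \&\ b \subseteq (p, \alpha) \ \&\
\chi_b \in \DD_\alpha\} \ \ .
\]
In either case, $\Sigma := \{(0, \chi_a) : a \in S\}$ is closed.
We define a continuous $\Theta : \Omega_\alpha \setminus \Sigma \to R$.
For successor $\alpha$, let $\Theta = 0$. For limit $\alpha$, the closed sets
\[
\{(d, \sigma) : \exists a \subseteq L \, [\sigma \res (p+1) = \chi_a]\}
\quad\mbox{and}\quad
\{(0, \sigma) : \sigma^{>p} \in \DD_\alpha\}
\]
meet exactly in $\Sigma$. So, $\Omega_\alpha \setminus \Sigma$ has a relatively
clopen subset $E$ which contains the trace of the first and misses the second.
Let $\Theta = 0$ off $E$. For $(d, \sigma) \in E$, let
$\Theta(d, \sigma) = v$ if $\Psi(d, \sigma^{>p})$ has the form $(m, v)$, and
let $\Theta(d, \sigma) = 1$ otherwise.

Call $n$ \emph{active} iff $m_n = m$, and either $a_n \in S$ or
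$v_n \in R_{k(a_n)}$, and, when $\alpha$ is a limit, $c_n > p$. Define
\[
\Gamma_t(x) = \begin{cases}
R & \mbox{if } x \in \Sigma, \\
\Theta(x) + R_{k(a)} & \mbox{if } x = (0, \chi_a) \notin \Sigma, \\
\{v_n\} & \mbox{if } x \in U_n,\ n \mbox{ is active, and } a_n \in S, \\
\{\Theta(x) + v_n\} & \mbox{if } x \in U_n,\ n \mbox{ is active, and }
a_n \notin S, \\
\{\Theta(x)\} & \mbox{otherwise.}
\end{cases}
\]

To see that $\Gamma_t$ is closed, let $(x_j, g_j) \in \Gamma_t$ converge to
$(x, g)$. There is no problem if $x \in \Sigma$ or if $x \in U_n$ for an active
$n$, so assume neither. If $g_j = \Theta(x_j)$ infinitely often, then
$g = \Theta(x) \in \Gamma_t(x)$. Otherwise, almost every $x_j$ is special or
is in $U_n$ for an active $n$, and each such $U_n$ is used only finitely often.
By $(*)$, we get finite sets $b_j$ with $(0, \chi_{b_j}) \to x$, such that for
large $j$ we have $b_j \notin S$ and $g_j \in \Theta(x_j) + R_{k(b_j)}$.
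If one set $b$ occurs infinitely often, then $x = (0, \chi_b)$ and
$g \in \Theta(x) + R_{k(b)}$. If not, then $k(b_j) \to \infty$ and
$g = \Theta(x)$.

(R1) and (R2) are clear. For (R3) and (R4), use an increasing sequence of
active $n$ with $a_n = a$. Choose them so that $v_n \to g$ if $a \in S$, and
$v_n \to g - \Theta(0, \chi_a)$ if $a \notin S$.
The points considered in (R5 -- R8) lie in no $U_n$ with $n$ active, so these
requirements follow from the definition of $\Theta$.
In (R9), $\sigma^{>p(t^\ell)}$ is the same for all $\ell$, and $(d, \sigma)$
is in the set $E$ for each $\ell$. At most one of the three labels is the first
coordinate of $\Psi(d, \sigma^{>p(t^\ell)})$, and at most one is $m_n$ for an
$n$ with $(d, \sigma) \in U_n$. A remaining label gives the value $1$.
\end{proof}

\section{A Host Space}
\label{sec-host}

We now prove Theorem \ref{thm-host}. Let $z = (y, g) \in K \times R^{T^+}$.
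We say that $z$ is \emph{over} $y$, and that $z$ \emph{lies on} $t$ iff $y$
does. If $u \in T$, or $u$ is the union of a chain in $T$, then the
\emph{pattern} of $z$ along $u$ is
\[
z[u] = \langle g(u \res (\xi+1)) : \xi < \lh(u) \rangle \ \ .
\]

\begin{definition}
$H$ is the set of all $z = (y, g) \in K \times R^{T^+}$ such that
$g(t) \in \Gamma_t(d_t(y), z[t \res \alpha])$ whenever $t \in T^+$ has level
$\alpha$.
\end{definition}

$H$ is closed in the product, so it is compact and zero-dimensional.
By (R1), there is a choice for $g(t)$ only when $y$ lies on $t$ and
$z[t \res \alpha]$ is of the form $\chi_a$. Thus, the coordinates of $z$ of
level less than $\delta$ are determined by $y$ and $z[u_y \res \delta]$.
Since all sections are nonempty, any pattern along $u_y \res \delta$ which obeys
the relations belongs to some point of $H$ over $y$.

For the next four lemmas, fix a closed $F \subseteq H$.
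The first one produces points of $F$ which have the same ordinary pattern along
several different nodes.

\begin{lemma}
\label{lemma-common}
Let $M$ be a model containing $F$, let $\delta = \delta_M$, and let
$a \subseteq \gamma < \delta$ with $a$ finite. For $i < n$, suppose that
$z_i \in F$ is over $y_i$ and lies on $t_i \in T_{\delta+1}$, and
$z_i[t_i \res \delta] = \chi_a$. Then there are $\sigma \in R^\delta$ and points
$z^*_i \in F$ over $y_i$ such that $z^*_i[t_i \res \delta] = \sigma$ for all $i$,
$\sigma \res \gamma = \chi_a$, and $(0, \sigma)$ is ordinary.
\end{lemma}
\begin{proof}
It is enough to prove the \emph{weak conclusion}, in which ``$(0, \sigma)$ is
ordinary'' is replaced by ``$\sigma \ne \chi_a$''. Indeed, if this yields
$\sigma = \chi_{a'}$, then $a' \supsetneqq a$, and we apply it again with $a'$
and a larger $\gamma$. If the process never stops, then a cluster point of the
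resulting sequence in $F^n$ has a common pattern which takes the value $1$
infinitely often.

By Lemma \ref{lemma-tree}(2), we may increase $\gamma$ so that, with
$\beta = \delta$:
\begin{itemizz}
\item[$(\dag)$] For each $\xi \in [\gamma, \beta)$, the nodes
$t_i \res (\xi+1)$ all have the same type, and
$a \subseteq L(t_i \res (\xi+1))$.
\end{itemizz}
Keeping $n, a, \gamma$ fixed, call $(\beta, \vec t, \vec z\,)$ \emph{bad} iff
$\gamma \le \beta < \omega_1$, each $z_i \in F$ lies on $t_i \in T_{\beta+1}$,
each $z_i[t_i \res \beta] = \chi_a$, $(\dag)$ holds, and the weak conclusion
fails with $\beta$ in place of $\delta$. Suppose that our given triple is bad.
The set of bad triples is in $M$, so there are bad triples with arbitrarily
large $\beta$.

Let $M'$ be a model containing $F$, $\gamma$, and the set of bad triples, and
let $\eta = \delta_{M'}$. By Lemma \ref{lemma-tree}(1), choose bad triples
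$(\beta^\ell, \vec t\,^\ell, \vec z\,^\ell)$, for $\ell < 3$, such that
$\beta^\ell > \eta$ and the three numbers $t^\ell_0(\eta)$ are distinct.
Say $z^\ell_i$ is over $y^\ell_i$. Choose $\rho \in (\gamma, \eta)$ above all the
$p(t^\ell_i \res (\eta+1))$, and so large that for each $\xi \in [\rho, \eta)$,
all $3n$ nodes $t^\ell_i \res (\xi+1)$ have the same type.

Fix an integer $j$ greater than all the $t^\ell_i(\eta)$ and
$t^\ell_i(\beta^\ell)$. The nodes $t^\ell_i \res \rho$ are in $M'$.
By elementarity, $M'$ contains ordinals $\bar\eta, \bar\beta^\ell$ with
$\rho < \bar\eta < \bar\beta^\ell$, nodes
$\bar t^\ell_i \in T_{\bar\beta^\ell + 1}$, and points
$\bar z^\ell_i \in F$ over orders $\bar y^\ell_i$, such that:
\begin{itemizz}
\item[a.] $\bar z^\ell_i$ lies on $\bar t^\ell_i$, and
$\bar z^\ell_i[\bar t^\ell_i \res \bar\beta^\ell] = \chi_a$.
\item[b.] $\bar t^\ell_i \res \rho = t^\ell_i \res \rho$, \
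$\bar t^\ell_i(\bar\eta) = t^\ell_i(\eta)$, \ and
$\bar t^\ell_i(\bar\beta^\ell) = t^\ell_i(\beta^\ell)$.
\item[c.] All $3n$ nodes $\bar t^\ell_i$ agree on $[\rho, \bar\eta)$. For each
$\ell$, the $n$ nodes $\bar t^\ell_i$ agree on $[\gamma, \bar\beta^\ell)$.
\item[d.] $\bar y^\ell_i$ and $y^\ell_i$ order $\{0, \ldots, j\}$ in the same way.
\end{itemizz}
We examine the \emph{new} points along the \emph{old} nodes. Let
\[
d^\ell_i(\xi) = d_{t^\ell_i \res (\xi+1)}(\bar y^\ell_i)
\quad\mbox{and}\quad
\sigma^\ell_i = \bar z^\ell_i[t^\ell_i \res \beta^\ell] \ \ .
\]
By Lemma \ref{lemma-sym}, $d^\ell_i(\xi)$ is independent of $i$ for
$\xi < \beta^\ell$. Apply that lemma also to the nodes
$t^\ell_i \res (\eta+1)$ and $\bar t^\ell_i \res (\bar\eta+1)$, with $\rho$ in
place of $\gamma$. It shows that $d^\ell_i(\xi)$ is independent of both $i$ and
$\ell$ for $\xi \le \eta$.

Since $\bar\beta^\ell < \eta < \beta^\ell$ and nodes are 1-1, (b) shows that
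$\bar t^\ell_i$ is not an initial segment of $t^\ell_i$. So, if
$d^\ell_i(\xi) = 0$, then $t^\ell_i \res (\xi+1)$ is an initial segment of
$\bar t^\ell_i \res \bar\beta^\ell$, and $\sigma^\ell_i(\xi) = \chi_a(\xi)$ by (a).
This happens for all $\xi < \rho$, and does not happen for $\xi = \eta$.
If $d^\ell_i(\xi) > 0$, then by (R1), $\sigma^\ell_i(\xi)$ is determined by
$d^\ell_i(\xi)$, $\sigma^\ell_i \res \xi$, and the type of
$t^\ell_i \res (\xi+1)$. By induction on $\xi$, it follows that $\sigma^\ell_i$ is
independent of $i$, and $\sigma^\ell_i \res \eta$ is independent of both $i$ and
$\ell$. Now (R9) gives an $\ell$ with $\sigma^\ell_0(\eta) = 1$.

One $\ell$ works for infinitely many $j$. Take a cluster point in $F^n$ of the
corresponding tuples $\langle \bar z^\ell_i : i < n \rangle$. By (d), its entries
are over the $y^\ell_i$. They have a common pattern along the
$t^\ell_i \res \beta^\ell$, which agrees with $\chi_a$ below $\gamma$ and is $1$
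at $\eta$. So, the $\ell^{\mathrm{th}}$ triple is not bad, a contradiction.
\end{proof}

Above an ordinary pattern, all values are determined by our rules. Taking a limit
of such points, we can add finitely many $1$s to a pattern and change nothing else.

\begin{lemma}
\label{lemma-add}
Let $M$ be a model containing $F$, let $\delta = \delta_M$, let
$a \subseteq \gamma < \delta$ with $a$ finite, and let
$\kappa \in \omega \times Q$. Suppose that $z \in F$ is over $y$ and lies on
$t \in T_\delta$, and $z[t] = \chi_a$. Then there is a $z^* \in F$ over $y$ with
$z^*[t] = \chi_{a \cup b}$, where $\emptyset \ne b \subseteq [\gamma, \lh(t))$,
$t$ is decreasing on $b$, and $w(\min b) = \kappa$.
\end{lemma}
\begin{proof}
Increase $\gamma$ so that $a \subseteq L(t \res (\xi+1))$ whenever
$\gamma \le \xi < \lh(t)$. Call a pair $(t, z)$, with $t$ of any length at least
$\gamma$, \emph{bad} iff $t$ has this property, $z \in F$ lies on $t$,
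$z[t] = \chi_a$, and the conclusion fails. If the given pair is bad, then, as
before, there are bad pairs of arbitrarily large length.

Since $w\iv\{\kappa\}$ is stationary, there is a model $M'$ containing $F$,
$\gamma$, and the set of bad pairs, such that $\eta = \delta_{M'}$ satisfies
$w(\eta) = \kappa$. Choose three bad pairs $(t^\ell, z^\ell)$ of length greater
than $\eta$, with the $t^\ell(\eta)$ distinct. Choose $\gamma_j \nearrow \eta$,
all above $\gamma$ and the $p(t^\ell \res (\eta+1))$.
Apply Lemma \ref{lemma-common} to $M'$, $\gamma_j$, and the nodes
$t^\ell \res (\eta+1)$, obtaining points $z^\ell_j \in F$.
By (R9), there is an $\ell$ such that $z^\ell_j[t^\ell](\eta) = 1$ for infinitely
many $j$. Keep only these $j$, and drop the superscript $\ell$. Let
\[
b = \{\eta\} \cup \{\alpha \in (\eta, \lh(t)) :
\alpha \mbox{ is a limit and } p(t \res (\alpha+1)) < \eta\} \ \ .
\]
If $\alpha \in b$, then $t(\alpha) < t(\xi)$ for all $\xi \in [\eta, \alpha)$.
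So, $t$ is decreasing on $b$, and $b$ is finite. Take $j$ so large that for each
$\alpha \in b \setminus \{\eta\}$, the ordinal $\gamma_j$ exceeds
$p(t \res (\alpha+1))$ and all those ladder points of $\alpha$ which are below
$\eta$.

We show by induction that $z_j[t](\alpha) = \chi_b(\alpha)$ whenever
$\eta \le \alpha < \lh(t)$. This holds at $\eta$. For $\alpha > \eta$, let
$\sigma = z_j[t \res \alpha]$ and $p = p(t \res (\alpha+1))$. Then $(0, \sigma)$ is
ordinary, because $(0, \sigma \res \eta)$ is. Recall that $t$ agrees with
$e_\alpha$ on $(p, \alpha)$. If $\alpha$ is a successor, then (R5) gives the value
$0$. If $\alpha$ is a limit and $p \ge \eta$, then
$\sigma^{>p} = \chi_{b \cap (p, \alpha)} \in \DD_\alpha$, so (R6) gives $0$.
Finally, suppose that $\alpha \in b$, and let $c$ be the least ladder point of
$\alpha$ with $c \ge \eta$. Then $t(c) < t(\xi)$ for all $\xi \in (c, \alpha)$, so
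$b$ misses $(c, \alpha)$. Hence $\sigma^{>p}$ vanishes outside $[\gamma_j, c]$,
which lies in one block. Also, $\sigma \res (p+1) = \chi_a$, and $\sigma$ is $0$ or
$1$ at every ladder point. So (R7) gives $1$.

Any cluster point $z^*$ of the $z_j$ now has $z^*[t] = \chi_{a \cup b}$, and is
over the same order as $z$. So, $(t, z)$ is not bad, a contradiction.
\end{proof}

\begin{lemma}
\label{lemma-full}
Let $M$ be a model containing $F$, and let $\delta = \delta_M$. Suppose that
$z \in F$ is over $y$ and lies on $s \in T_{\delta+1}$, and
$z[s \res \delta] = \chi_a$, where $a \subseteq L(s)$. Then for each $v \in R$,
there is a $z^* \in F$ over $y$ with $z^*[s] = \chi_a {}\cat v$.
\end{lemma}
\begin{proof}
By compactness, we may assume that $v \in Q$. Fix $\gamma \in (p(s), \delta)$.
Lemma \ref{lemma-add} gives a point of $F$ over $y$ with pattern
$\chi_{a \cup b}$ along $s \res \delta$, where $b \subseteq [\gamma, \delta)$ and
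$w(\min b) = (s(\delta), v)$. Since $s$ agrees with $e_\delta$ on $b$, we have
$\chi_b \in \DD_\delta$. Apply Lemma \ref{lemma-add} to this new point, adding a
set $b'$ which lies above $c(b)$ and above all $\xi < \delta$ with
$s(\xi) \le s(\min b)$. Then $\chi_{b \cup b'} \notin \DD_\delta$. By (R8), the
resulting point has its $s^{\mathrm{th}}$ coordinate in
$v + R_{k(a \cup b \cup b')}$. As $\gamma \nearrow \delta$, we have
$k(a \cup b \cup b') \to \infty$, so a cluster point is as required.
\end{proof}

\begin{lemma}
\label{lemma-spread}
Fix $y \in K$, $\delta < \lh(u_y)$, and a finite $a \subseteq \delta$. Let $Z$ be
the set of all $z \in H$ over $y$ with $z[u_y \res \delta] = \chi_a$. Suppose that
every $v \in R$ equals $z[u_y](\delta)$ for some $z \in F \cap Z$. Then
$Z \subseteq F$.
\end{lemma}
\begin{proof}
For $\delta < \alpha \le \lh(u_y)$, let $Z_\alpha$ and $F_\alpha$ be the sets of
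patterns along $u_y \res \alpha$ of the points of $Z$ and of $F \cap Z$,
respectively. These sets are compact. We show by induction that
$F_\alpha = Z_\alpha$; the case $\alpha = \lh(u_y)$ is the lemma.
The case $\alpha = \delta + 1$ is the hypothesis, and limit stages follow by
compactness.

Assume that $F_\alpha = Z_\alpha$, and fix $\sigma \cat g \in Z_{\alpha+1}$.
If $(0, \sigma)$ is ordinary, then $\sigma$ has only one continuation, so
$\sigma \cat g \in F_{\alpha+1}$. Otherwise, $\sigma = \chi_b$ for some $b$, and it
suffices to approximate $\sigma \cat g$ by continuations of ordinary members of
$Z_\alpha$. If $\alpha = \zeta + 1$, use (R3). The patterns
$(\chi_b \res \zeta) \cat r_j$ are in $Z_\alpha$ for large $j$, because the section
at level $\zeta$ is open. If $\alpha$ is a limit, use (R4). For large $j$ we have
$\zeta_j > \delta$ and $b \subseteq L(u_y \res (\zeta_j + 1))$, so by (R2), some
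member of $Z_\alpha$ extends $(\chi_b \res \zeta_j) \cat r$.
\end{proof}

\begin{proofof}{Theorem \ref{thm-host}}
For $\delta < \omega_1$, let $\pi_\delta$ be the projection of $H$ which keeps $y$
and the coordinates of level less than $\delta$. Its range is compact metric.
We begin with an observation. Suppose that $\delta_n \nearrow \delta$, and that
$z \ne z'$ are points over $y$ with $\pi_\delta(z) = \pi_\delta(z')$. Their patterns
along $u_y$ first differ at some level $\alpha \ge \delta$, where the input must be
special. So $z[u_y \res \delta] = \chi_a$ for a finite $a$, and for all large $n$,
\[
z[u_y \res \delta_n] = z'[u_y \res \delta_n] = \chi_a
\quad\mbox{and}\quad a \subseteq L(u_y \res (\delta_n + 1)) \ \ . \tag{$\ddag$}
\]

Let $F$ be closed. Choose $\delta_n \nearrow \delta$ so that each $\delta_n$ is
$\delta_M$ for a model $M$ containing $F$. If $z \in F$, $z' \ne z$, and
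$\pi_\delta(z') = \pi_\delta(z)$, then $(\ddag)$ and Lemmas \ref{lemma-full} and
\ref{lemma-spread} give $z' \in F$. So, $F = \pi_\delta\iv(\pi_\delta(F))$ is a
$G_\delta$. Thus, $H$ is HL.

With the same $F$ and $\delta$, let $F' \subseteq F$ be a separable closed set with
$\pi_{\delta+\omega}(F') = \pi_{\delta+\omega}(F)$. Given $z' \in F$, choose
$z \in F'$ with the same image. If $z \ne z'$, then the observation gives
$(\ddag)$ at some level $\delta + n$. By (R2), all $v \in R$ occur at this level
among the points of $H$ over $y$ with pattern $\chi_a$ below it. These points are in
$F$, so the same patterns of length $\delta + n + 1$ occur in $F'$.
Lemma \ref{lemma-spread}, applied to $F'$, gives $z' \in F'$. So, all closed sets
are separable. Since $H$ is first countable, it is HS.

Finally, for each $\alpha$, choose $t \in T_{\alpha+1}$ and $y$ lying on $t$. Fix a
nonempty clopen $W \subseteq R \setminus \{0,1\}$. Let $C_\alpha$ be the set of all
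$z \in H$ over $y$ such that $z[t] = \chi_\emptyset {}\cat v$ for some $v \in W$.
By (R2) and (R1), there is exactly one such $z$ for each $v$, so $C_\alpha$ is a
Cantor set. These sets are disjoint, since $\alpha$ is the first level at which
$z[u_y]$ is nonzero. Each continuous real-valued function factors through some
$\pi_\delta$, and $\pi_\delta$ is constant on $C_\alpha$ for $\alpha \ge \delta$.
In particular, $H$ is not metrizable, so its weight is $\aleph_1$.
\end{proofof}

\section{A Self-Similar Continuum}
\label{sec-cont}

We use the following facts from dimension theory; see \cite{ENG}.
A normal space which is a countable union of closed sets with $\dim \le n$ has
$\dim \le n$. An inverse limit of compacta with $\dim \le n$ has $\dim \le n$.
For nonempty compacta, $\dim(Y \times Y') \le \dim Y + \dim Y'$.
For regular HL spaces, $\ind = \Ind$, and $\ind = 0$ iff $\dim = 0$.

\begin{definition}
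Let $B$ be compact. For $\alpha < \omega_1$, let the $N_\alpha \subseteq B$ be
pairwise disjoint closed sets, let $Y_\alpha$ be a nonempty compactum, and let
$h_\alpha : B \setminus N_\alpha \to Y_\alpha$ be continuous. The \emph{resolution}
of $B$ is the compactum
\[
Z = \Big\{(x, \vec y\,) \in B \times \prod_{\alpha < \omega_1} Y_\alpha :
\forall \alpha \, [x \notin N_\alpha \to y_\alpha = h_\alpha(x)]\Big\} \ \ .
\]
Let $\pi : Z \to B$ be the projection. For $A \subseteq \omega_1$, let $Z_A$ be the
projection of $Z$ into $B \times \prod_{\alpha \in A} Y_\alpha$.
Call $\alpha$ \emph{good} for a closed $F \subseteq B$ iff the closure of the graph
of $h_\alpha \res (F \setminus N_\alpha)$ contains
$(F \cap N_\alpha) \times Y_\alpha$.
\end{definition}

The fiber $\pi\iv\{x\}$ is a copy of $Y_\alpha$ if $x \in N_\alpha$, and is a
singleton if $x$ is in no $N_\alpha$. So, when all the $Y_\alpha$ are connected,
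preimages of subcontinua of $B$ are connected.

\begin{lemma}
\label{lemma-resolve}
\begin{itemizz}
\item[1.] If $P \subseteq Z$ is closed and $\alpha$ is good for $\pi(P)$, then
$P \supseteq \pi\iv(\pi(P) \cap N_\alpha)$.
\item[2.] Suppose that $B$ and the $Y_\alpha$ are HS and HL, the $N_\alpha$ are
metrizable, and for each closed $F \subseteq B$, all but countably many $\alpha$ are
good. Then $Z$ is HS and HL.
\item[3.] If $B$ is HL, $\dim B \le 1$, each $\dim N_\alpha = 0$, and each
$\dim Y_\alpha \le 1$, then $\dim Z \le 1$.
\end{itemizz}
\end{lemma}
\begin{proof}
For (1), the image of $P$ in $Z_{\{\alpha\}}$ is closed and contains the graph of
$h_\alpha \res (\pi(P) \setminus N_\alpha)$, and the map $Z \to Z_{\{\alpha\}}$ is
1-1 over $N_\alpha$.

For any $A$, the space $Z_A$ is the union of a copy of
$B \setminus \bigcup_{\alpha \in A} N_\alpha$ and copies of
$N_\alpha \times Y_\alpha$ for $\alpha \in A$. In (3), the countable sum theorem
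therefore gives $\dim Z_A \le 1$ for finite $A$, and $Z$ is the inverse limit of these
spaces.

In (2), the same decomposition shows that $Z_A$ is HS and HL for countable $A$.
Given a closed $P \subseteq Z$, let $A$ be the set of $\alpha$ which are not good for
$\pi(P)$. By (1), $P$ is the full preimage of its image in $Z_A$, so $P$ is a
$G_\delta$. Choose a separable closed $P' \subseteq P$ with the same image in $Z_A$.
Then $\pi(P') = \pi(P)$, so $P'$ is also the full preimage, and $P' = P$. Thus $Z$ is
HL and all its closed sets are separable, so it is HS.
\end{proof}

From now on, $B$ is the cone over the space $H$ of Theorem \ref{thm-host}, obtained
from $H \times [0,1]$ by collapsing $H \times \{0\}$ to a vertex. It is an HS and HL
continuum with $\dim B = \ind B = 1$.

The sets $N_\alpha$ will be zero-dimensional, but will project onto long subintervals
of $[0,1]$. Maps from the Cantor set onto an interval play a similar role in
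Lokucievski\u{\i}'s example. Choose
$\varepsilon_\alpha \in \{1/2, 1/3, \ldots\}$, using each value uncountably often,
and let $\varphi_\alpha$ map $R$ continuously onto $[\varepsilon_\alpha, 1]$.
Identify $C_\alpha$ with $R \times R$, and let
\[
G_\alpha = \{((u, v), \varphi_\alpha(u)) : u, v \in R\} \ \ , \qquad
N_\alpha = \{((u, 0), \varphi_\alpha(u)) : u \in R\} \ \ .
\]
The $N_\alpha$ are disjoint Cantor subsets of $B$. Choose a continuous
$f_\alpha : B \to [0, \infty)$ whose zero set is $N_\alpha$, such that
\[
f_\alpha((u, v), \varphi_\alpha(u)) = \sum_{i < \omega} v(i) 2^{-i-1} \ \ .
\]
To get $f_\alpha$, take a non-negative extension of this function from $G_\alpha$ to
$B$, and add a non-negative function whose zero set is $G_\alpha$.

A \emph{dense ray} in $Y$ is a continuous $\lambda : [0, \infty) \to Y$ such that each
$\lambda([n, \infty))$ is dense.

\begin{lemma}
\label{lemma-good}
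Suppose that $h_\alpha(x) = \lambda_\alpha(1/f_\alpha(x))$, where $\lambda_\alpha$ is a
dense ray in $Y_\alpha$. Let $F \subseteq B$ be closed. For all but countably many
$\alpha$, $F$ contains each set $C_\alpha \times \{s\}$ which it meets. Every $\alpha$
with this property is good for $F$.
\end{lemma}
\begin{proof}
Let $F$ be the zero set of a continuous $f$. For all but countably many $\alpha$, the
functions $f(\cdot, s)$ are constant on $C_\alpha$ for all rational $s$, and hence for
all $s$. This proves the first statement. For the second, suppose that
$x = ((u, 0), \varphi_\alpha(u)) \in F$. Then $F$ contains all the points
$((u, v), \varphi_\alpha(u))$. So, on each neighborhood of $x$ in $F$, the function
$f_\alpha$ takes all sufficiently small positive values, and $h_\alpha$ takes a dense
set of values.
\end{proof}

We now iterate the resolution $\omega$ times.
Let $B^0 = B \setminus \bigcup_\alpha N_\alpha$. The points of $H$ which lie in none of
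the sets $R \times \{0\} \subseteq C_\alpha$ are dense in $H$, because the $C_\alpha$ are
disjoint and $R \times \{0\}$ is nowhere dense in $C_\alpha$. Take a countable dense set
of such points. Running up and down the segment of the cone over each of them infinitely
often, we get a dense ray $\lambda$ in $B$ whose range lies in $B^0$.

\begin{definition}
$X$ is the set of all $x = \langle x_\tau : \tau \in \omega_1^{<\omega} \rangle$, with
each $x_\tau \in B$, such that
\[
x_{\tau \cat \alpha} = \lambda(1/f_\alpha(x_\tau))
\quad\mbox{whenever}\quad x_\tau \notin N_\alpha \ \ .
\]
For $n < \omega$, $X_n$ is the projection of $X$ onto the coordinates $\tau$ of length
at most $n$.
\end{definition}

$X$ is compact, $X_0 = B$, and $X$ is the inverse limit of the $X_n$. If
$x_\emptyset \in B^0$, then every $x_\tau$ is in $B^0$ and is a continuous function of
$x_\emptyset$. So, $\lambda$ lifts uniquely to continuous maps $\lambda^n$ into $X_n$ and
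$\lambda^\omega$ into $X$. Group the nonempty $\tau$ by their first entries. This exhibits
$X_{n+1}$ as the resolution of $B$ with all $Y_\alpha = X_n$ and
$h_\alpha = \lambda^n(1/f_\alpha)$. It also exhibits $X$ as the resolution of $B$ with all
$Y_\alpha = X$ and $h_\alpha = \lambda^\omega(1/f_\alpha)$.

\begin{proofof}{Theorem \ref{thm-main}}
First, each $\lambda^n$ is a dense ray. Assume this for $n$. By Lemma \ref{lemma-good},
every $\alpha$ is good for $B$. The closure of a tail of $\lambda^{n+1}$ projects onto $B$,
so it is all of $X_{n+1}$ by Lemma \ref{lemma-resolve}(1). It follows that
$\lambda^\omega$ is a dense ray too.

By induction, using Lemmas \ref{lemma-resolve} and \ref{lemma-good}, each $X_n$ is an HS
and HL continuum with $\dim X_n \le 1$. These properties pass to limits of inverse
sequences, so $X$ has them. Since $X$ is a continuum with more than one point,
$\dim X = 1$.

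For (2), let $o$ be the unique point over the vertex. Let $U$ be an open neighborhood of $o$
which misses $\pi\iv(H \times \{1\})$, and let $F = \pi(\partial U)$. Since $F$ misses the
vertex, $F \subseteq H \times [\varepsilon, 1]$ for some $\varepsilon > 0$. The preimage of
each segment of the cone is connected, and meets both $U$ and its complement. So, $F$ meets
every segment. Choose $\alpha$ with $\varepsilon_\alpha \le \varepsilon$ which has the
property in Lemma \ref{lemma-good}. Then $F \supseteq C_\alpha \times \{s\}$ for some
$s \in [\varepsilon_\alpha, 1]$, so $F$ contains a point $x \in N_\alpha$. By
Lemma \ref{lemma-resolve}(1), $\partial U$ contains $\pi\iv\{x\}$, which is a copy of $X$.

For (3), a continuous map from $X$ into a metric space depends on only countably many
coordinates $\tau$. Choose an $\alpha$ which is not the first entry of any of them. Then the
map is constant on $\pi\iv\{x\}$ for each $x \in N_\alpha$. In particular, $X$ is not
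metrizable, and its weight is $\aleph_1$.
\end{proofof}

\section{Remarks and Further Examples}
\label{sec-rem}

The spaces $X_n$ realize the finite values of the inductive dimension.

\begin{proofof}{Theorem \ref{thm-finite}}
We show that $\ind X_{n-1} = n$. This holds for $n = 1$. Assume it for $n$, let
$Y = X_{n-1}$, and let $Z = X_n$, viewed as a resolution of $B$. The proof of
Theorem \ref{thm-main}(2) shows that the boundaries of small neighborhoods of the point over
the vertex contain copies of $Y$. So, $\ind Z \ge n + 1$.

For the other inequality, we prove, first for $j = 0$ and then for $j = 1$:
\[
\mbox{if } E \subseteq B \mbox{ is closed and } \ind E \le j,
\mbox{ then } \ind \pi\iv(E) \le n + j \ \ .
\]
Fix $z \in \pi\iv(E)$. If $\pi(z) \in B^0$, then the preimages of neighborhoods of $\pi(z)$
in $E$ form a base at $z$. We may take their boundaries to be empty if $j = 0$, and to lie
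over closed sets with $\ind \le 0$ if $j = 1$.

Now let $\pi(z) \in N_\alpha$. Let $Z'$ be the part of $Z_{\{\alpha\}}$ over $E$, and let
$z'$ be the image of $z$. The preimages of neighborhoods of $z'$ in $Z'$ form a base at $z$.
Let $A = (E \cap N_\alpha) \times Y$. Then $\ind A \le n$, and $Z' \setminus A$ embeds in
$E$, so $\Ind(Z' \setminus A) \le j$. Given a closed $G \subseteq Z'$ missing $z'$, choose a
closed $P_0 \subseteq A$ with $\ind P_0 < n$ such that $A \setminus P_0$ splits into disjoint
relatively open sets $U_0 \ni z'$ and $V_0 \supseteq G \cap A$. In the normal space
$Z' \setminus P_0$, enlarge $U_0$ and $V_0 \cup G$ to open sets with disjoint closures. In
$Z' \setminus A$, separate the traces of these closures by a relatively closed $P_1$ with
$\Ind P_1 < j$. Then $P = P_0 \cup P_1$ is a closed set which separates $z'$ from $G$ in $Z'$.

If $j = 0$, then $P = P_0$, and its preimage in $Z$ is homeomorphic to $P_0$. If $j = 1$, then
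the projection of $P$ into $B$ is a compact set covered by $N_\alpha$ and a copy of the
$\sigma$-compact set $P_1$. So, it has $\ind \le 0$ by the countable sum theorem, and the
preimage of $P$ has $\ind \le n$ by the case $j = 0$.
\end{proofof}

\begin{proofof}{Theorem \ref{thm-embed}}
The cone over $Y_\alpha$ is an HS and HL continuum. It is separable and pathwise connected, so
it has a dense ray $\lambda_\alpha$. Resolve $B$ into these cones, using
$h_\alpha = \lambda_\alpha(1/f_\alpha)$. By Lemmas \ref{lemma-resolve} and \ref{lemma-good},
the result is an HS and HL continuum. For each $\alpha$, take a copy of $Y_\alpha$ in the fiber
over one point of $N_\alpha$. A continuous map into a metric space factors through $Z_A$ for
some countable $A$, so it is constant on the copies with $\alpha \notin A$.
\end{proofof}

The space $X$ contains arcs, so it is not weird. Some tame subsets are unavoidable in a ZFC
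example, since under PFA every infinite HL continuum has a Cantor subset \cite{HK2}.
We do not know whether ZFC yields an HL continuum with $\dim = 1$ all of whose infinite
subcontinua have $\ind > 1$, or an HL continuum with $\dim = 2$ which has no closed subset with
$\dim = 1$.

\end{document}
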